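\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}

\title{A 6-approximation algorithm for ATSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm for the asymmetric traveling salesman problem whose tours cost at most $6$ times the value of the standard LP relaxation.
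The best previous bound, both for the approximation ratio and for the integrality ratio, was about $12.26$.
For unweighted digraphs, and more generally for node-weighted instances, we obtain the ratio $4$; the best previous ratio for unweighted digraphs was about $5.83$.
The algorithm uses neither vertebrate pairs nor Svensson's iterative algorithm.
It decomposes the graph along long paths and joins these paths by a single minimum-cost circulation.
\end{abstract}

\section{Introduction}

In the asymmetric traveling salesman problem (ATSP) one has to find a cheapest round trip through a given set of cities, where the cost of traveling between two cities may depend on the direction.
How well this problem can be approximated, and how far its optimum can be from the value of its standard linear programming relaxation, are central questions of combinatorial optimization.

For $n$ cities, Frieze, Galbiati, and Maffioli~\cite{FGM82} achieved the ratio $\log_2 n$, and Asadpour, Goemans, M\k{a}dry, Oveis Gharan, and Saberi~\cite{AGM17} achieved $O(\log n/\log\log n)$.
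Svensson~\cite{Sve15} obtained a constant ratio for node-weighted instances, which include unweighted digraphs.
Svensson, Tarnawski, and V\'egh extended his method first to two edge weights~\cite{STV18} and then to all instances~\cite{STV20}, with ratio $506$.

Traub and Vygen lowered the constant to $22+\epsilon$ in~\cite{TV22}, which is the starting point of this paper, and later to $17+\epsilon$ in their book~\cite{TV25}.
In 2026, Vygen~\cite{Vyg26} brought it below $14.7$, and Hajiaghayi and Yun~\cite{HY26} reached $6+\sqrt2+\sqrt{15+6\sqrt2}+\epsilon\approx 12.26+\epsilon$.
For unweighted digraphs the best ratio so far is Vygen's $3+2\sqrt2+\epsilon\approx 5.83+\epsilon$.
All these constants also bound the integrality ratio, which is known to be at least~$2$~\cite{CGK06}.
They all rest on Svensson's algorithm, which repeatedly computes subtour covers and restarts whenever it finds a better initial solution.
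As noted in~\cite{HY26}, a recent construction of strong thin trees~\cite{OAI26} gives another route to a constant ratio, with an unspecified constant.

We replace Svensson's algorithm, and the recursive reduction that surrounds it, by one decomposition and one circulation problem.
The resulting tour costs at most $6$ times the LP value (Theorem~\ref{thm:main}).
For node-weighted instances it costs at most $4$ times the LP value (Theorem~\ref{thm:node}).
By a reduction of Li~\cite{Li26}, the path version then has a $(6+\epsilon)$-approximation algorithm.

\section{Outline}

An instance consists of a strongly connected digraph $G=(V,E)$ and costs $c:E\to\mathbb{R}_{\ge0}$.
We assume that $n:=|V|\ge2$ and that there are no loops or parallel edges.
A multi-set $F$ of edges is \emph{Eulerian} if in-degree and out-degree agree at every vertex, and it is a \emph{tour} if moreover $(V,F)$ is connected.
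For $U\subseteq V$ we denote by $\delta^-(U)$, $\delta^+(U)$, and $E[U]$ the edges entering $U$, leaving $U$, and inside $U$.
We write $d(p,q)$ for the distance from $p$ to $q$ in $(G,c)$.
A path may consist of a single vertex.
By $\LP$ we denote the value of the relaxation
\begin{equation}\label{eq:lp}\tag{ATSP LP}
\begin{aligned}
\min\ c(x)\quad\text{subject to}\quad x(\delta^-(v))&=x(\delta^+(v)) &&(v\in V),\\
x(\delta^-(U))&\ge 1 &&(\emptyset\ne U\subsetneq V),\\
x_e&\ge0 &&(e\in E).
\end{aligned}
\end{equation}

The main idea is easiest to see in an unweighted digraph.
Take a shortest path between two vertices at maximum distance, delete its vertices, and recurse on the strongly connected components of what remains.
Every vertex set $K$ that arises gets a path $P_K$, its \emph{spine}, whose length is the diameter of $G[K]$.
The spines partition $V$, so these diameters sum to less than $n$.

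Now list the sets in depth-first order, with siblings in topological order.
Then every edge entering $K$ starts on an earlier spine.
An LP solution sends at least one unit of flow into $K$, and a detour of this unit along $P_K$ costs at most three times the diameter of $G[K]$.
So there is a fractional circulation of cost at most $\LP+3n$ in which every spine but the first is traversed by one unit coming from earlier spines.
This condition can be written as a network flow constraint.
Hence an integral circulation of no larger cost satisfies it too, and such a circulation connects all spines.

For general costs we start from the reduction of \cite{STV20,TV22} to instances whose costs are given by a weighted laminar family (Section~\ref{sec:laminar}).
In Section~\ref{sec:regions} we carry out the above decomposition inside every set $L$ of this family, in such a way that the total cost of all spines is at most $\LP$.
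Section~\ref{sec:connect} describes the circulation problem and settles the node-weighted case.
A difficulty remains in general: flow that comes from outside $L$ is of no use for connecting the spines inside $L$.
In Section~\ref{sec:plans} we overcome this by doubling the LP solution and paying for every spine a fourth time.
This gives the ratio $2+4=6$.

Several ingredients come from earlier work.
Paying for paths inside a set with the dual weight that one long path visits is an idea of~\cite{STV20}.
Our spines are essentially the paths from which Traub and Vygen~\cite{TV22} build their backbones.
Auxiliary vertices that force an integral circulation to cross given sets were introduced by Svensson~\cite{Sve15}, and Hajiaghayi and Yun~\cite{HY26} include the cost of the resulting repairs in the objective, as we do.
Our splitting of the LP solution into two parts is a version of the witness flows of \cite{STV18,STV20}, and it is doubled for the same reason as in~\cite{TV22}.
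Deleting vertices and recursing on strongly connected components is familiar from directed elimination forests; see~\cite{Gru12}.
What is new is that such a decomposition orders the spines in advance, so that connectivity becomes a flow constraint, and that this can be done for all sets of the laminar family at once.

\section{Reducing to laminar instances}\label{sec:laminar}

A family of sets is \emph{laminar} if any two of its members are nested or disjoint.
We use a slight variant of the strongly laminar instances of~\cite{TV22} that also covers node-weighted instances.

\begin{definition}\label{def:laminar}
A \emph{laminar instance} $(G,\cL,w,x)$ consists of a digraph $G=(V,E)$ and
\begin{enumerate}[(i)]\itemsep0pt
\item a laminar family $\cL$ of nonempty subsets of $V$ that contains $V$ and all singletons, such that $G[L]$ is strongly connected for every $L\in\cL$;
\item weights $w_L\ge0$ for $L\in\cL$, with $w_V=0$;
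\item a feasible solution $x$ to \eqref{eq:lp} with $x(\delta^-(L))=1$ for all $L\in\cL$ with $1<|L|<n$.
\end{enumerate}
The cost of an edge $e$ is $c(e):=\sum_{L\in\cL:\,e\in\delta^-(L)}w_L$.
\end{definition}

In a laminar instance we have
\begin{equation}\label{eq:weight}
w(\cL)\ :=\ \sum_{L\in\cL}w_L\ \le\ \sum_{L\in\cL}w_L\cdot x(\delta^-(L))\ =\ c(x).
\end{equation}

\begin{theorem}[{\cite[Section~3]{TV22}}]\label{thm:reduction}
Let $\alpha\ge1$.
Suppose that a tour of cost at most $\alpha\cdot c(x)$ can be found in polynomial time for every laminar instance.
Then a tour of cost at most $\alpha\cdot\LP$ can be found in polynomial time for every instance of ATSP.
\end{theorem}

\begin{proof}
Traub and Vygen prove this with the hypothesis made for \emph{strongly laminar} instances.
In these, $G$ is strongly connected, $x$ is a positive feasible solution to \eqref{eq:lp}, and $\cL$ is a laminar family.
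Every $L\in\cL$ induces a strongly connected subgraph, satisfies $x(\delta^-(L))=x(\delta^+(L))=1$, and has a weight $y_L>0$.
An edge costs the total $y$-weight of the sets that it enters or leaves.

We obtain a laminar instance by setting $w_L:=2y_L$ and adding $V$ and the missing singletons with weight zero.
A circulation sends as much flow into a set as out of it, so this changes neither $c(x)$ nor the cost of any tour.
\end{proof}

The only other fact that we take from \cite{TV22} is the existence of what they call nice paths.

\begin{lemma}[{\cite[Section~3]{TV22}}]\label{lem:nice}
Let $G'$ be a strongly connected digraph, and let $\cL'$ be a laminar family of vertex sets that induce strongly connected subgraphs of $G'$.
For any vertices $u,v$ one can find in polynomial time a $u$-$v$-path in $G'$ that enters each set of $\cL'$ at most once.
\end{lemma}

From now on we fix a laminar instance $(G,\cL,w,x)$.

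\section{Decomposing into regions}\label{sec:regions}

We call a set $L\in\cL$ with $|L|\ge2$ a \emph{level}.
Its \emph{children} are the maximal members of $\cL$ properly contained in $L$; they partition $L$.
Let $E_L$ be the set of edges that join two different children of $L$, and let $x_L$ be the vector that agrees with $x$ on $E_L$ and is zero elsewhere.
The sets $E_L$ partition $E$, so $x=\sum_L x_L$.

\begin{definition}
A \emph{region of level $L$} is a nonempty set $K\subsetneq L$ that is a union of children of $L$ and for which $G[K]$ is strongly connected.
We also call $V$ a region; it has no level.
\end{definition}

The level of a region $K\ne V$ is unique: it is the smallest member of $\cL$ that properly contains~$K$.
For every region $K$ the family $\cL\cup\{K\}$ is laminar.

Let $K$ be a region.
We apply Lemma~\ref{lem:nice} to $G[K]$ and $\{L\in\cL:L\subseteq K\}$ and compute one path for every ordered pair of vertices of $K$.
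The \emph{spine} $P_K$ is a most expensive one among these paths.
Let $u_K$ be its first and $v_K$ its last vertex, and let
\[
\cL_K\ :=\ \{L\in\cL:\ L\subseteq K,\ L\cap V(P_K)\ne\emptyset\}.
\]
The spine enters only sets of $\cL_K$, and each of them at most once. Therefore
\begin{equation}\label{eq:spine}
d(p,q)\ \le\ c(P_K)\ \le\ w(\cL_K)\qquad\text{for all }p,q\in K.
\end{equation}

The following procedure, started with $K=V$, builds a tree $T_L$ for every level $L$.
The nodes of $T_L$ are subsets of $L$.
A \emph{topological order} of strongly connected components is one in which all edges between components point from an earlier to a later one.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Procedure} $\textsc{Decompose}(K)$
\begin{enumerate}\itemsep1pt
\item Compute the spine $P_K$.
\item Let $\cU$ contain the pair $(L,L)$ for every level $L\in\cL_K$. If $K\ne V$, also add the pair $(L,K)$, where $L$ is the level of $K$.
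\item For every $(L,U)\in\cU$ do the following.
\begin{enumerate}\itemsep1pt
\item Let $C_L(U)$ be the union of the children of $L$ that are contained in $U$ and meet $P_K$. We call it the \emph{core} of $U$ in $T_L$.
\item Let $K_1,\dots,K_m$ be the vertex sets of the strongly connected components of $G[U\setminus C_L(U)]$, in a topological order. Make them the \emph{successors} of $U$ in $T_L$.
\item Call $\textsc{Decompose}(K_i)$ for $i=1,\dots,m$.
\end{enumerate}
\end{enumerate}
\end{minipage}}
\medskip

Let $\cK$ be the family of all sets on which the procedure is called.

\begin{lemma}\label{lem:decomposition}
All members of $\cK$ are regions, and the procedure runs in polynomial time.
Let $\cK_L$ denote the members of $\cK$ of level $L$. Then the following holds.
\begin{enumerate}[(a)]\itemsep0pt
\item The families $\cL_K$ for $K\in\cK$ partition $\cL$. In particular, $|\cK|\le n$ and $\sum_{K\in\cK}c(P_K)\le w(\cL)$.
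\item For every level $L$, the tree $T_L$ has root $L$, and its other nodes are the members of $\cK_L$. Every node is the disjoint union of its core and its successors. So the cores in $T_L$ partition $L$.
\item Every core in $T_L$ is a union of children of $L$ that all meet one common spine. For $K\in\cK_L$ this spine is $P_K$, and $V(P_K)\subseteq C_L(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a call on a region $K$.
Call a set \emph{missed} if it is maximal among the members of $\cL$ that are contained in $K\setminus V(P_K)$.
As $\cL$ contains all singletons, the missed sets partition $K\setminus V(P_K)$.

We claim that the missed sets are exactly the children of $L$ contained in $U\setminus C_L(U)$, taken over all $(L,U)\in\cU$.
Such a child is missed because it avoids $P_K$ while $L$ does not.
Conversely, let $M$ be missed, and let $L$ be the level of which it is a child.
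If $L\subseteq K$, then $L\in\cL_K$ by the maximality of $M$, and so $(L,L)\in\cU$.
Otherwise $M$ is a maximal member of $\cL$ inside $K$, so $K$ has level $L$ and $(L,K)\in\cU$.
In both cases $M\subseteq U\setminus C_L(U)$, which proves the claim.

Different pairs in $\cU$ have different levels, and every missed set induces a strongly connected subgraph.
Hence every set $K_i$ in step~3(b) is a union of missed children of $L$, and thus a region of level $L$.
The regions created in this call partition $K\setminus V(P_K)$.
A member of $\cL$ inside $K$ either belongs to $\cL_K$ and is contained in none of them, or does not belong to $\cL_K$ and is contained in exactly one of them.
By induction on $|K|$, the families $\cL_{K'}$, for $K'=K$ and all regions $K'$ created recursively from $K$, partition $\{L\in\cL:L\subseteq K\}$.

For $K=V$ this is the first statement of (a).
Every $\cL_K$ contains a singleton, so there are at most $n$ calls, and the running time is polynomial.
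The cost bound follows from \eqref{eq:spine}.
By~(a), each pair $(L,L)$ occurs in exactly one call.
A pair $(L,K)$ with $K\in\cK_L$ occurs only in the call on $K$.
Now (b) and (c) follow from step~3.
\end{proof}

For a level $L$ we define two linear orders on the nodes of $T_L$.
Both are preorders of the tree: a node is listed first, followed by the subtrees of its successors, one after another.
In $\prec_{\tin}$ the successors are taken in the order $K_1,\dots,K_m$, and in $\prec_{\tout}$ they are taken in the order $K_m,\dots,K_1$.

\begin{lemma}\label{lem:order}
Let $L$ be a level, $K\in\cK_L$, and $(p,q)\in E[L]$.
\begin{enumerate}[(a)]\itemsep0pt
\item If $(p,q)$ enters $K$, then $p$ lies in the core of a node $J$ of $T_L$ with $J\prec_{\tin}K$.
\item If $(p,q)$ leaves $K$, then $q$ lies in the core of a node $J$ of $T_L$ with $J\prec_{\tout}K$.
\end{enumerate}
\end{lemma}

\begin{proof}
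For (a), let $U$ be the smallest node of $T_L$ that contains both $K$ and $p$.
Then $U\ne K$, so some successor $K_j$ of $U$ contains $K$, and $p\notin K_j$.
If $p\in C_L(U)$, take $J=U$.
Otherwise $p$ lies in another successor $K_i$ of $U$, and the edge $(p,q)$ shows that $i<j$.
Then the whole subtree of $K_i$ precedes $K$ in $\prec_{\tin}$, and $p$ lies in one of its cores.
Part (b) is symmetric.
\end{proof}

\section{Connecting the spines}\label{sec:connect}

In this section we show how a single circulation problem yields a tour.
The circulation problem depends on a choice for each level, which we call a plan.

\begin{definition}
A \emph{plan} for a level $L$ consists of a linear order of the nodes of $T_L$ that begins with the root, and of a \emph{type}, either $\tin$ or $\tout$, for every $K\in\cK_L$.
For $K\in\cK_L$ we denote by $A_K$ the union of the cores of the nodes that come before $K$ in this order.
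\end{definition}

\subsection{Rounding}

Given a plan for every level, we define a digraph $H$ with vertex set $V$.
For all $p,q\in V$ it has an \emph{ordinary} arc $(p,q)$ of cost $d(p,q)$; this includes loops of cost zero.
For every $K\in\cK\setminus\{V\}$ it also has a set $S_K$ of \emph{special} arcs, one for each $p\in A_K$.
\begin{itemize}\itemsep0pt
\item If $K$ has type $\tin$, the arc goes from $p$ to $v_K$ and costs $d(p,u_K)+c(P_K)$.
\item If $K$ has type $\tout$, the arc goes from $u_K$ to $p$ and costs $c(P_K)+d(v_K,p)$.
\end{itemize}
Every arc of $H$ stands for a walk in $G$ with the same ends and the same cost.
For an arc of $S_K$ this walk contains $P_K$ and a vertex of $A_K$.

By a \emph{flow} we mean any nonnegative vector $z$ on the arcs of $H$, and we write $\cost(z)$ for its cost.
Its \emph{excess} at a vertex is the inflow minus the outflow.
We regard a nonnegative vector $x'$ on $E$ as a flow on the corresponding ordinary arcs; then $\cost(x')\le c(x')$.

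\begin{lemma}\label{lem:rounding}
Let a plan be given for every level.
Suppose there exists a circulation $z$ in $H$ with $z(S_K)=1$ for all $K\in\cK\setminus\{V\}$.
Then we can compute in polynomial time a tour of cost at most $\cost(z)+2c(P_V)$.
\end{lemma}

\begin{proof}
If $K$ has type $\tin$, all arcs of $S_K$ have the head $v_K$.
We let them end in a new vertex $a_K$ instead, and add an arc $(a_K,v_K)$ of cost zero with lower and upper capacity~$1$.
If $K$ has type $\tout$, we let the arcs of $S_K$ start in a new vertex $a_K$, and add an arc $(u_K,a_K)$ of the same kind.
The feasible circulations in the resulting network correspond to the circulations in $H$ that send exactly one unit over each $S_K$.

This minimum-cost circulation problem has an integral optimum $z^*$, which can be found in polynomial time (see \cite[Chapter~12]{Sch03}), and $\cost(z^*)\le\cost(z)$.
After removing all flow on cycles of ordinary arcs, $z^*$ is a sum of fewer than $n$ cycles.
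Replace every unit of $z^*$ on an arc by the corresponding walk in $G$.
Then add $P_V$ and a shortest path from its last to its first vertex.
The resulting multi-set $F$ is Eulerian and contains all spines.
By \eqref{eq:spine} it costs at most $\cost(z)+2c(P_V)$.

We show by induction on $|L|$ that every $L\in\cL$ lies in one connected component of $(V,F)$.
This is trivial for singletons, so let $L$ be a level.
By the induction hypothesis and Lemma~\ref{lem:decomposition}(c), each core in $T_L$ lies in one component.
For $K\in\cK_L$, the walk chosen from $S_K$ connects $V(P_K)\subseteq C_L(K)$ to a core that comes earlier in the plan for $L$.
Hence all cores in $T_L$ lie in the same component, and they cover $L$.
The case $L=V$ shows that $F$ is a tour.
\end{proof}

\subsection{Inserting spines into a flow}

It remains to choose the plans and to show that a cheap circulation $z$ exists.
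We obtain $z$ from a multiple of $x$ by local changes; see Figure~\ref{fig:operations}.
For $A,B\subseteq V$ let $z(A,B)$ be the total flow on the \emph{ordinary} arcs with tail in $A$ and head in $B$.

Suppose that $K$ has type $\tin$ and $z(A_K,K)\ge1$.
To \emph{insert} $K$, we select a total of exactly one unit of the flow on the ordinary arcs from $A_K$ to $K$.
The amount selected on an arc $(p,q)$ is removed from this arc.
It is added both to the arc of $S_K$ from $p$ to $v_K$ and to the ordinary arc $(v_K,q)$.

Symmetrically, suppose that $K$ has type $\tout$ and $z(K,A_K)\ge1$.
Then we select one unit on ordinary arcs $(p,q)$ from $K$ to $A_K$, and move it to the ordinary arcs $(p,u_K)$ and the arcs of $S_K$ from $u_K$ to $q$.

\begin{figure}[t]
\begin{center}
\begin{tikzpicture}[>=latex,dot/.style={circle,fill,inner sep=1.4pt}]
\draw[gray] (2.7,0) ellipse (1.8 and 1.25);
\node[gray] at (4.4,-1.05) {$K$};
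\node[dot,label=left:$p$] (p) at (0,0.1) {};
\node[dot,label=below:$q$] (q) at (2.1,-0.6) {};
\node[dot,label=above:$u_K$] (u) at (1.9,0.5) {};
\node[dot,label=above:$v_K$] (v) at (3.5,0.5) {};
\draw[->,dashed] (p)--(q);
\draw[->,thick] (p)--(u);
\draw[->,line width=1.6pt] (u)--node[below]{$P_K$}(v);
\draw[->,thick] (v) to[bend left=35] (q);
\begin{scope}[xshift=7cm]
\draw[gray] (2.5,-0.3) ellipse (1.4 and 0.85);
\node[gray] at (3.95,-1.05) {$M$};
\node[dot,label=left:$p$] (p2) at (0,0.3) {};
\node[dot,label=below:$s$] (s) at (1.8,-0.3) {};
\node[dot,label=below:$t$] (t) at (3.2,-0.3) {};
\node[dot,label=right:$q$] (q2) at (5,0.3) {};
\draw[->,dashed] (p2)--(s);
\draw[->,dashed] (t)--(q2);
\draw[->,thick] (p2) to[bend left=25] (q2);
\draw[->,thick] (t)--(s);
\end{scope}
\end{tikzpicture}
\end{center}
\caption{Flow on the dashed arcs is replaced by flow on the solid ones.
Left: inserting a region $K$ of type $\tin$; the walk from $p$ to $v_K$ is one special arc.
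Right: bypassing a region $M$, as in the proof of Lemma~\ref{lem:level}.}
\label{fig:operations}
\end{figure}

\begin{lemma}\label{lem:insert}
Inserting $K$ preserves all excesses, adds one unit of flow to $S_K$, and increases the cost by at most $3c(P_K)$.
\end{lemma}

\begin{proof}
Only the cost needs an argument.
For type $\tin$, the increase per unit of flow taken from $(p,q)$ is
\[
d(p,u_K)+c(P_K)+d(v_K,q)-d(p,q)\ \le\ d(q,u_K)+c(P_K)+d(v_K,q).
\]
Since $q\in K$, this is at most $3c(P_K)$ by \eqref{eq:spine}.
Type $\tout$ is symmetric.
\end{proof}

The next lemma shows that nested regions do not compete for flow.

\begin{lemma}\label{lem:family}
Let $\cJ\subseteq\cK_L$ be a family of regions of type $\tin$ such that, in the plan for $L$, each of them comes before its proper subsets in $\cJ$.
Let $z$ be a flow with $z(A_K,K)\ge1$ for all $K\in\cJ$.
Then all members of $\cJ$ can be inserted, one after another.
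The same holds for type $\tout$ if $z(K,A_K)\ge1$ for all $K\in\cJ$.
\end{lemma}

\begin{proof}
We insert the regions in the order of the plan.
Suppose we insert $K$, and let $J\in\cJ$ come later.
If $J\cap K=\emptyset$, then no ordinary arc with head in $J$ is affected.
Otherwise $J\subsetneq K$, and $v_K\in C_L(K)\subseteq A_J$.
Flow that is removed from an arc $(p,q)$ with $q\in J$ reappears on $(v_K,q)$, which goes from $A_J$ to $J$.
So $z(A_J,J)$ never decreases before $J$ is inserted.
Type $\tout$ is symmetric.
\end{proof}

\subsection{Node-weighted instances}

An instance of ATSP is \emph{node-weighted} if there are weights $w_q\ge0$ for $q\in V$ such that every edge $(p,q)$ costs $w_q$.
Unweighted digraphs are the case $w\equiv1$.

\begin{theorem}\label{thm:node}
For every node-weighted instance of ATSP, a tour of cost at most $\LP+3\sum_{q\in V}w_q\le4\cdot\LP$ can be computed in polynomial time.
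\end{theorem}

\begin{proof}
Let $x$ be an optimum solution to \eqref{eq:lp}, and let $\cL$ consist of $V$ and the singletons, with $w_{\{q\}}:=w_q$.
This is a laminar instance whose only level is $V$.
As the plan we take the order $\prec_{\tin}$ and give all regions type $\tin$.
By Lemma~\ref{lem:order}(a) we have $x(A_K,K)\ge x(\delta^-(K))\ge1$ for all $K\in\cK_V$.
By Lemmas~\ref{lem:insert} and~\ref{lem:family}, we can insert all these regions into $x$, and we obtain a circulation of cost at most $c(x)+3\sum_{K\ne V}c(P_K)$.
Lemma~\ref{lem:rounding} yields a tour of cost at most $c(x)+3\sum_{K\in\cK}c(P_K)$.
The claim follows from Lemma~\ref{lem:decomposition}(a) and \eqref{eq:weight}.
\end{proof}

\section{Computing plans}\label{sec:plans}

Throughout this section we fix a level $L$.
We say that a flow $z$ \emph{serves} a plan for $L$ if
\begin{itemize}\itemsep0pt
\item $z$ has the same excess as $2x_L$ at every vertex, and
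\item $z(S_K)=1$ for all $K\in\cK_L$, and $z$ is zero on all other special arcs.
\end{itemize}
Our goal is the following theorem.

\begin{theorem}\label{thm:plan}
We can compute in polynomial time a plan for $L$ that is served by a flow of cost at most
\[
2c(x_L)+4\sum_{K\in\cK_L}c(P_K).
\]
\end{theorem}

\subsection{Outline}

If $L\ne V$, a region $K\in\cK_L$ may receive much of its flow from outside $L$, and it may send much of its flow out of $L$.
Lemma~\ref{lem:order} says nothing about such edges.
We therefore write $x=f+g$, where $g$ never enters $L$ and $f$ never leaves $L$.
One of the two parts carries at least half a unit through $K$.
After doubling, there is enough flow for type $\tin$ if this part is $g$, and for type $\tout$ if it is $f$.

The two types cannot be mixed freely, because two regions might then be connected only to each other.
So we let all regions of type $\tin$ come first, and we make their flow bypass the regions of type $\tout$.
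This causes an extra cost at some regions.
In the mirror-image plan the regions of type $\tout$ come first.
No region causes extra cost in both plans, and we take the better one.

\subsection{Splitting the LP solution}

\begin{lemma}\label{lem:witness}
We can compute in polynomial time vectors $f,g\in\mathbb{R}^E_{\ge0}$ with $f+g=x$ such that
\begin{enumerate}[(a)]\itemsep0pt
\item $g$ is zero on $\delta^-(L)$, and $f$ is zero on $\delta^+(L)$;
\item both $f$ and $g$ satisfy flow conservation at every vertex of $L\setminus C_L(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $L=V$, take $f=0$ and $g=x$.
Otherwise, every set $U$ with $C_L(L)\subseteq U\subseteq L$ is a nonempty proper subset of $V$, and so $x(\delta^-(U))\ge1$.
By the max-flow min-cut theorem, one unit can be sent from $V\setminus L$ to $C_L(L)$ within the capacities $x$.
Decompose it into paths and cycles, discard the cycles, and shorten every path so that it starts at its last vertex outside $L$.
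Let $f\le x$ be the resulting vector, and set $g:=x-f$.

Every path uses exactly one edge of $\delta^-(L)$ and none of $\delta^+(L)$.
So $f$ is zero on $\delta^+(L)$, and $f(\delta^-(L))=1=x(\delta^-(L))$ by Definition~\ref{def:laminar}(iii).
This gives (a).
Part (b) holds for $f$ by construction, and then for $g$ because $x$ is a circulation.
\end{proof}

Every $K\in\cK_L$ is contained in $L\setminus C_L(L)$.
So we can define
\[
f_K:=f(\delta^-(K))=f(\delta^+(K))\qquad\text{and}\qquad g_K:=g(\delta^-(K))=g(\delta^+(K)),
\]
and we have
\begin{equation}\label{eq:fg}
f_K+g_K\ =\ x(\delta^-(K))\ \ge\ 1.
\end{equation}
Let $\cM_g$ be the family of maximal sets among the $K\in\cK_L$ with $g_K<\frac12$.
Define $\cM_f$ in the same way with $f_K<\frac12$.

\subsection{Two plans}

\begin{lemma}\label{lem:level}
For each of $\cM=\cM_g$ and $\cM=\cM_f$ we can compute in polynomial time a plan for $L$ that is served by a flow of cost at most
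\[
2c(x_L)+3\sum_{K\in\cK_L}c(P_K)+2\sum_{M\in\cM}c(P_M).
\]
\end{lemma}

\begin{proof}
We first treat $\cM=\cM_g$. Its members are pairwise disjoint.

\medskip\noindent\textbf{The plan.}
A region $K\in\cK_L$ gets type $\tout$ if it is contained in a member of $\cM$, and type $\tin$ otherwise.
Note that $g_K\ge\frac12$ if $K$ has type $\tin$.
The plan lists first the root, then the regions of type $\tin$ in the order $\prec_{\tin}$, and finally the regions of type $\tout$ in the order $\prec_{\tout}$.

We write $2x_L=z^{\tin}+z^{\tout}$ as follows.
On an edge $e\in E_L$ with both ends in the same member of $\cM$, we set $z^{\tin}_e:=0$ and $z^{\tout}_e:=2x_e$.
On every other edge $e\in E_L$, we set $z^{\tin}_e:=2g_e$ and $z^{\tout}_e:=2f_e$.
We modify these two flows separately and add them at the end.
We will use that every $K\in\cK_L$ is a union of children of $L$.
Hence an edge entering $K$ belongs to $E_L\cup\delta^-(L)$, and an edge leaving $K$ belongs to $E_L\cup\delta^+(L)$.

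\medskip\noindent\textbf{Regions of type $\tout$.}
Let $K\in\cK_L$ with $K\subseteq M\in\cM$, and let $e\in\delta^+(K)$.
If $e$ stays inside $M$, then $z^{\tout}_e=2x_e$.
If $e$ leaves $M$, then $z^{\tout}_e=2f_e=2x_e-2g_e$; for $e\in\delta^+(L)$ this holds because $f_e=0$.
Hence the flow of $z^{\tout}$ that leaves $K$ is at least
\[
2x(\delta^+(K))-2g(\delta^+(M))\ \ge\ 2-2g_M\ >\ 1.
\]
By Lemma~\ref{lem:order}(b), all this flow goes to cores of nodes $J\prec_{\tout}K$.
Such a node comes before $K$ in the plan, whether it is the root or has type $\tin$ or $\tout$.
So $z^{\tout}(K,A_K)\ge1$.
By Lemma~\ref{lem:family} we can insert all regions of type $\tout$ into $z^{\tout}$.

\medskip\noindent\textbf{Regions of type $\tin$.}
We process the regions of type $\tin$ and the members of $\cM$ together, in the order $\prec_{\tin}$, and modify $z^{\tin}$ as we go.
Those not yet processed are called \emph{pending}.
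The \emph{block} of a region of type $\tin$ is its core, and the block of $M\in\cM$ is $M$ itself.
These blocks and $C_L(L)$ partition $L$.

Let $Q$ be the union of $C_L(L)$ and the cores of the regions of type $\tin$ that have already been processed.
Since $\prec_{\tin}$ is a preorder of the tree, $Q$ is disjoint from every pending region.
We maintain the following invariants for every pending region $J$.
They refer to the flow of $z^{\tin}$ on ordinary arcs only.
\begin{enumerate}[({I}1)]\itemsep0pt
\item The flow entering $J$ is $2g_J$.
\item Every arc that carries flow into $J$ has its tail in $Q$ or in the block of a pending region $J'\prec_{\tin}J$.
\item If $J\in\cM$, the flow leaving $J$ is at most $2g_J$.
\end{enumerate}

No pending region is properly contained in a member of $\cM$.
So an edge with both ends in the same member of $\cM$ does not enter a pending region.
As $g$ is zero on $\delta^-(L)$, invariant (I1) holds initially.
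Invariant (I2) holds initially by Lemma~\ref{lem:order}(a), because a core contained in $M\in\cM$ belongs to a node that does not precede $M$.
Invariant (I3) holds by the definition of $z^{\tin}$.

Now we process the first pending region.
By (I2), all flow entering it comes from $Q$.

\smallskip\noindent\textit{Case 1: it is a region $K$ of type $\tin$.}
Then $Q=A_K$, and (I1) gives $z^{\tin}(A_K,K)\ge2g_K\ge1$.
We insert $K$.
Afterwards the core of $K$, which contains $v_K$, is part of $Q$.

\smallskip\noindent\textit{Case 2: it is a region $M\in\cM$.}
Let $\beta$ be the amount of flow leaving $M$.
By (I1) and (I3) we have $\beta\le2g_M<1$, and at least $\beta$ units enter $M$.
We pair up all the flow leaving $M$ with an equal amount of flow entering $M$.
Whenever an amount on a leaving arc $(t,q)$ is paired with the same amount on an entering arc $(p,s)$, we remove it from both arcs and add it to the ordinary arcs $(p,q)$ and $(t,s)$; see Figure~\ref{fig:operations}.
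This preserves all excesses.
Since $s,t\in M$, inequality \eqref{eq:spine} shows that the cost increase per unit is
\[
d(p,q)+d(t,s)-d(p,s)-d(t,q)\ \le\ d(s,t)+d(t,s)\ \le\ 2c(P_M).
\]
So the cost increases by at most $2c(P_M)$ in total.
Afterwards no flow leaves $M$.

\smallskip
In both cases, the effect on the ordinary arcs is that some flow keeps its head and gets a new tail.
The old and the new tail lie in the updated set $Q$ in Case~1, and in $Q\cup M$ in Case~2.
These sets are disjoint from all regions that are still pending.
Hence the amounts of flow entering and leaving these regions do not change, and (I1) and (I3) are preserved.
Invariant (I2) is preserved as well.
In Case~1 the block just processed becomes part of $Q$, and the new tail $v_K$ lies in it.
In Case~2 no flow leaves the block just processed any more, and every new arc has its tail in $Q$ or lies inside $M$.

\medskip\noindent\textbf{The cost.}
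Let $z$ be the sum of the two modified flows.
Every $K\in\cK_L$ has been inserted exactly once, and no excess has changed, so $z$ serves the plan.
We started with $\cost(2x_L)\le2c(x_L)$.
The claimed bound follows from Lemma~\ref{lem:insert} and the estimate in Case~2.

\medskip\noindent\textbf{The mirror image.}
For $\cM=\cM_f$ we reverse all edges and spines.
At the same time we exchange $f$ with $g$, type $\tin$ with type $\tout$, and $\prec_{\tin}$ with $\prec_{\tout}$.
The argument above used the costs only through the triangle inequality for $d$, the bound $d(p,q)\le c(p,q)$ on edges, and the first inequality of \eqref{eq:spine}.
These facts, the constraints of \eqref{eq:lp}, and Lemmas~\ref{lem:decomposition}(b,c), \ref{lem:order}, and~\ref{lem:witness} are invariant under this exchange.
So the same proof applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plan}]
By \eqref{eq:fg}, no region belongs to both $\cM_f$ and $\cM_g$.
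Hence one of these two families, say $\cM$, satisfies
\[
2\sum_{M\in\cM}c(P_M)\ \le\ \sum_{K\in\cK_L}c(P_K).
\]
We take the plan that Lemma~\ref{lem:level} provides for this family.
\end{proof}

\section{The main result}

We now put the parts together.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given any instance of ATSP, finds a tour of cost at most $6$ times the value of \eqref{eq:lp}.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:reduction} it suffices to consider a laminar instance $(G,\cL,w,x)$.
We call $\textsc{Decompose}(V)$ and compute a plan for every level by Theorem~\ref{thm:plan}.
Let $z$ be the sum of the flows that serve these plans.
It has the same excesses as $\sum_L2x_L=2x$, so it is a circulation.
Moreover, $z(S_K)=1$ for all $K\in\cK\setminus\{V\}$.
By Lemma~\ref{lem:rounding} we can compute a tour of cost at most
\[
2c(x)+4\sum_{K\in\cK\setminus\{V\}}c(P_K)+2c(P_V)\ \le\ 2c(x)+4w(\cL)\ \le\ 6c(x),
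\]
where we used Lemma~\ref{lem:decomposition}(a) and \eqref{eq:weight}.
\end{proof}

The flow $z$ is needed only in the analysis.
Once the laminar instance is known, the algorithm computes paths and strongly connected components, one maximum flow per level, and one minimum-cost circulation.
Theorems~\ref{thm:node} and~\ref{thm:main} also give the following.

\begin{corollary}
The integrality ratio of \eqref{eq:lp} is at most $6$.
On node-weighted instances, and in particular on unweighted digraphs, it is at most $4$. \qed
\end{corollary}

In the path version of ATSP, the walk has to start and end at two given vertices.
Li~\cite[Theorems~1.1 and~1.3]{Li26} showed that, for all constants $\alpha>1$ and $\epsilon>0$, an $\alpha$-approximation algorithm for ATSP yields an $(\alpha+\epsilon)$-approximation algorithm for the path version, and that the same holds within the class of unweighted digraphs.

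\begin{corollary}
For every $\epsilon>0$, the path version of ATSP has a $(6+\epsilon)$-approximation algorithm, and a $(4+\epsilon)$-approximation algorithm on unweighted digraphs. \qed
\end{corollary}

Li's reduction compares with an optimum solution and not with an LP.
So this corollary does not improve the bound of~\cite{HY26} on the integrality ratio of the path LP.

The integrality ratio of \eqref{eq:lp} now lies between $2$ and $6$.
For unweighted digraphs, where the lower bound of $2$ also holds~\cite{KTV20}, it lies between $2$ and $4$.
We have no example showing that our analysis is tight.
Lemma~\ref{lem:insert} charges the cost of a whole spine for each of its two connecting paths, and a better choice of spines might reduce this.
It would also be interesting to know whether the doubling of the LP solution can be avoided.

\end{document}
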